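# The wrinkle cascade at the edge of a floating sheet: an exact solution

Claude

*Autonomous unpublished manuscript*

**Abstract.** A floating elastic film under lateral compression forms parallel wrinkles, which refine towards its free edge. We determine this cascade within the Föppl–von Kármán theory, in the regime where surface tension dominates. We compute the minimal edge energy up to a vanishing error, and we prove that all almost minimizers have the same explicit limiting spectrum. In units of the bulk wavenumber and of the capillary length, the active wavenumbers are $1,\sqrt2,\sqrt3,\dots$, and the $n$-th amplitude at distance $x$ from the edge is $2\sinh(x)e^{-nx}$. Close to the edge the spectrum becomes continuous and follows a Gamma law. Cascades with a bounded number of modes at each distance, including the conjectured period-fissioning patterns, fail to be optimal already at leading order.

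**Keywords:** Wrinkling, floating sheets, spectral measures, branching, pattern formation.

**MSC (2020):** 49J45, 49S05, 74G65, 74K20.

## 1. Introduction

A thin film that floats on water and is pushed together from two sides develops parallel wrinkles. Their wavelength is set by the bending stiffness of the film and the weight of the liquid. At a free edge the meniscus has to follow the wrinkles, and this favors a small amplitude. Since the film must still accommodate its excess length, the wrinkles become finer as they approach the edge. Huang, Davidovitch, Santangelo, Russell and Menon [9] observed that this happens through a *smooth cascade*, in which higher Fourier modes are gradually mixed in. We ask which modes an energy minimizer uses, and with which amplitudes.

The film occupies the half-plane $\{x_1>0\}$, with in-plane displacement $U$ and deflection $\xi$. A compression $\Delta>0$ is imposed by requiring that $U+\Delta x_2e_2$ and $\xi$ be $W$-periodic in $x_2$. With Poisson's ratio zero, the energy density is

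$$
\mathcal W=\frac Y2\Big|e(U)+\frac12\nabla\xi\otimes\nabla\xi\Big|^2+\frac B2|\nabla^2\xi|^2+\frac K2\xi^2-\gamma\,\partial_1U_1 .
$$

Here $e(U)$ is the symmetrized gradient, $Y$ and $B$ are the stretching and bending moduli, $K$ is the specific weight of the liquid, and $\gamma$ is the surface tension pulling at the edge. Let $\langle\cdot\rangle$ be the mean over a period, and let $\mathcal E_0$ be the energy density of the optimal bulk pattern. The edge energy per unit length is

$$
E(U,\xi)=\int_0^\infty\big(\langle\mathcal W\rangle-\mathcal E_0\big)\,dx_1+\min_{\zeta(0,\cdot)=\xi(0,\cdot)}\frac12\int_{-\infty}^0\big\langle\gamma|\nabla\zeta|^2+K\zeta^2\big\rangle\,dx_1, \tag{1.1}
$$

where the last term accounts for the meniscus.

The bulk wavenumber, the capillary length, the buckling stress and the excess compression are

$$
q_0=(K/B)^{1/4},\qquad \ell_c=(\gamma/K)^{1/2},\qquad \sigma=2\sqrt{BK},\qquad \Delta_*=\Delta-\sigma/Y .
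$$

We assume that $\Delta_*>0$ and that a period contains a whole number $N$ of bulk wrinkles. The problem then depends on three numbers,

$$
\varepsilon=\frac{\sigma}{Y\Delta_*},\qquad \Lambda=\frac{Y\Delta_*}{2\gamma},\qquad N=\frac{q_0W}{2\pi}\in\mathbb N .
$$

In [7, 9] smooth cascades are predicted in the window $\sigma\lesssim Y\Delta\lesssim\gamma$. For weaker tension one expects the sharp folds of Pomeau and Rica [14]. The interior of this window is the regime

$$
\varepsilon\to0,\qquad \Lambda\to0,\qquad N\to\infty, \tag{1.2}
$$

and we impose no relation between the three rates. In particular, (1.2) contains the limit of vanishing thickness $h$ with all other data fixed, where $\varepsilon\sim h^{1/2}$, $\Lambda\sim h$ and $N\sim h^{-3/4}$.

Davidovitch [7] studied a reduced model of the cascade, with a sinusoid prescribed at the edge. He considered patterns made of consecutive strips, each carrying two Fourier modes, and found a logarithmic energy numerically. His Conjecture II is that these *period-fissioning* patterns are the phases of the tension-dominated sheet.

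On the rigorous side, Kohn and Nguyen obtained upper and lower bounds for the floating sheet which match in scaling. We know their work through the accounts in [11] and in the introduction of [2]. Bella and Kohn [2] proved a related scaling law for the hanging drapes of [15]. Such laws leave the prefactor undetermined and, as stressed in [2], do not describe the minimizing pattern. Descriptions of minimizers are rare in branching problems. Two examples are Conti's theorem [6] for the Kohn–Müller model [12] and Bella's work [1] on the boundary of a wrinkled region.

We determine both the prefactor and the spectrum. In the regime (1.2),

$$
\inf E=\Delta_*\sqrt{B\gamma}\,\Big(2\log\frac1\varepsilon+C_*+o(1)\Big)
$$

with a universal constant $C_*$. Moreover, every almost minimizer has the form

$$
\xi\approx\frac{2\sqrt{2\Delta_*}}{q_0}\,\sinh\frac{x_1}{\ell_c}\ \sum_{n\ge1}e^{-nx_1/\ell_c}\,\varphi_n(q_0x_2),
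$$

where $\varphi_n$ has mean square one and oscillates with wavenumber $\sqrt n$. Thus infinitely many modes coexist at every distance from the edge. We also show that period fissioning does not give the ground state of the reduced model of [7] when the wavelength contrast is large. On the border of the window, where $\Lambda$ is of order one, we obtain the sharp leading constant and the spectrum at most small scales, but not the profile at distance $\ell_c$.

The method comes from Marziani's analysis of the Lamé problem [13], which builds on [1, 3]. Its main idea is to take the squared Fourier coefficients of the slope as a measure on frequencies. The arclength condition then prescribes the mass of this measure, and the leading energy becomes convex. Conversely, a measure is turned into a deformation by collecting its mass on a grid of frequencies and solving for the in-plane displacement.

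Three further ingredients are needed here. First, the convex problem can be solved exactly. One Lagrange multiplier makes all wavenumbers above $q_0$ marginally stable at once, so the arclength condition becomes the inversion of a Laplace transform. The one-dimensional identity behind this is the classical factorization for the Eckart potential [8, 10].

Second, the rescaled energy diverges. We isolate a core energy, as is done for Ginzburg–Landau vortices [4], and attach the core by the quadratic partition of unity familiar from IMS localization [5].

Third, the nonconvex errors must be summable over a diverging number of generations. For this we replace the uniform frequency grid of [13] by a graded one.

Section 2 contains the rescaling and the heuristics, and Section 3 the main results. Compactness and the lower bounds are proved in Section 4, and the upper bound in Section 5. Section 6 identifies the almost minimizers and treats period fissioning.

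## 2. Preliminaries

### 2.1. Notation

- (a) $a\lesssim b$ means $a\le Cb$, with $C$ universal unless stated otherwise.
- (b) A dot is the derivative of a function of one variable. Subscripts $x,y$ are partial derivatives.
- (c) $\|\cdot\|_p$ is the norm of $L^p(0,\infty)$, $\delta_k$ is the Dirac mass at $k$, and $\mathbb N=\{1,2,\dots\}$.
- (d) $\mathbb T=\mathbb R/2\pi N\mathbb Z$. If $\langle f\rangle=0$, then $\partial_y^{-1}f$ is the primitive of $f$ with mean zero.
- (e) For $k\in\mathbb Z/N$ we set $e_k=\sqrt2\sin ky$ if $k>0$, $e_k=\sqrt2\cos ky$ if $k<0$, and $e_0=1$.

### 2.2. The bulk problem

Let $F=e(U)+\frac12\nabla\xi\otimes\nabla\xi$ and $F^*=Y^{-1}\operatorname{diag}(\gamma,-\sigma)$. We expand $|F|^2$ around $F^*$, use $\langle\partial_2U_2\rangle=-\Delta$, and integrate by parts in $x_2$. This gives

$$
\langle\mathcal W\rangle=\mathcal E_0+\frac12\Big\langle Y|F-F^*|^2+\gamma(\partial_1\xi)^2+\big(\sqrt B\,\partial_{22}\xi+\sqrt K\,\xi\big)^2+B(\partial_{11}\xi)^2+2B(\partial_{12}\xi)^2\Big\rangle, \tag{2.1}
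$$

with $\mathcal E_0=\sigma\Delta-(\gamma^2+\sigma^2)/(2Y)$. All the squares vanish for $\xi=2q_0^{-1}\sqrt{\Delta_*}\sin(q_0x_2)$ and a suitable $U$. Hence $\mathcal E_0$ is the optimal bulk density, and (1.1) is well defined in $[0,\infty]$.

### 2.3. Scaling of the energy and heuristics

**Change of variables.** Put $x=x_1/\ell_c$, $y=q_0x_2$ and

$$
U_1=\frac\gamma Yx_1+\frac{\Delta_*}{q_0^2\ell_c}u,\qquad U_2=-\Delta x_2+\frac{\Delta_*}{q_0}v,\qquad \xi=\frac{\sqrt{2\Delta_*}}{q_0}w .
$$

A triple $(u,v,w)$ is *admissible* if $u,v\in W^{1,2}$ and $w\in W^{2,2}$ on $(0,R)\times\mathbb T$ for every $R$. Write $w=\sum_ka_k(x)e_k(y)$. Since $(q_0\ell_c)^{-2}=\Lambda\varepsilon$, identity (2.1) gives $E=\Delta_*\sqrt{B\gamma}\,\mathcal F$, where

$$
\mathcal F(u,v,w)=\int_0^\infty\Big\langle\frac1\varepsilon(v_y+w_y^2-1)^2+w_x^2+(w_{yy}+w)^2\Big\rangle dx+\mathcal M+\mathcal R, \tag{2.2}
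$$

$$
\mathcal M=\sum_k\Big(1+\frac{k^2}{\Lambda\varepsilon}\Big)^{1/2}a_k(0)^2,
$$

$$
\mathcal R=\int_0^\infty\Big\langle\frac\Lambda2(u_y+v_x+2w_xw_y)^2+\Lambda^2\varepsilon(u_x+w_x^2)^2+2\Lambda\varepsilon\, w_{xy}^2+\Lambda^2\varepsilon^2w_{xx}^2\Big\rangle dx .
$$

**Heuristics.** Away from the edge we expect $\mathcal R$ to be negligible and $\sum k^2a_k^2=1$. With a multiplier $P(x)$ for this constraint, the amplitudes should solve

$$
-\ddot a_k+(k^4+1)a_k=k^2P\,a_k .
$$

For $P=2\coth x$, the function $\sinh(x)e^{-k^2x}$ is a positive solution for *every* $k$. The constraint then asks us to write $\sinh^{-2}x$ as a superposition of the functions $e^{-2k^2x}$. The only way to do so is

$$
\frac1{\sinh^2x}=\sum_{n\ge1}4n\,e^{-2nx}. \tag{2.3}
$$

This suggests that the wavenumber $\sqrt n$ carries the fraction

$$
p_n(x):=4n\sinh^2(x)\,e^{-2nx}=n(1-e^{-2x})^2e^{-2(n-1)x}
$$

of the excess length. Direct computation gives

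$$
\sum_np_n=1,\qquad \sum_n\frac{p_n}n=1-e^{-2x},\qquad \sum_nnp_n=\coth x, \tag{2.4}
$$

$$
\dot p_n=2(\coth x-n)p_n,\qquad \int_0^\infty p_n\,dx=\frac1{n^2-1}\quad(n\ge2). \tag{2.5}
$$

The energy density of this profile behaves like $2/x$ near the edge. The divergence is cut off at $x\sim\varepsilon$, where the film prefers to be compressed.

## 3. Passage to measures and main results

A *family* is a collection $a=(a_k)$ of functions in $W^{1,2}_{\rm loc}([0,\infty))$, indexed by a finite or countable set of real frequencies.

**Definition 3.1 (Spectral measure and reduced energy).** For a family $a$ we set

$$
\mu_x=\sum_kk^2a_k(x)^2\,\delta_{|k|},\qquad A(x)=\sum_kk^2a_k(x)^2,
$$

$$
\mathcal G(a)=\frac1\varepsilon\int_0^\infty(A-1)^2dx+\sum_kQ_k(a_k)+\mathcal M,\qquad Q_k(f)=\int_0^\infty\big(\dot f^2+(k^2-1)^2f^2\big)dx .
$$

The distance of the rescaled spectrum from the Gamma law $4ge^{-2g}\,dg$ is

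$$
d(x)=\sup_{z>0}\Big|\mu_x\big(\{k:xk^2\le z\}\big)-\int_0^z4ge^{-2g}\,dg\Big| .
$$

For an admissible triple these quantities refer to the Fourier coefficients of $w$. Jensen's inequality and Plancherel's identity give

$$
\mathcal F(u,v,w)\ge\mathcal G(a). \tag{3.1}
$$

**Theorem 3.2 (Energy).** *Let $\bar\Lambda,\tau>0$. There are $c_0,C>0$, depending only on $\bar\Lambda$ and $\tau$, such that a) and b) hold for all $\varepsilon\le1$, $\Lambda\le\bar\Lambda$ and $N\in\mathbb N$.*

*a) $\ \big|\inf\mathcal F-2\log\frac1\varepsilon\big|\le C$.*

*b) Every family satisfies*

$$
\mathcal G(a)\ge2\log\frac1\varepsilon+c_0\int_{\{x\in(\varepsilon,1)\,:\,d(x)>\tau\}}\frac{dx}x-C .
$$

*c) There is a universal constant $C_*$ such that, in the regime (1.2),*

$$
\inf\mathcal F=2\log\frac1\varepsilon+C_*+o(1).
$$

**Theorem 3.3 (The cascade).** *Consider a sequence of parameters satisfying (1.2), and admissible triples with $\mathcal F(u,v,w)-\inf\mathcal F\to0$. Then the following hold along the whole sequence.*

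*a) For every bounded continuous $\chi$, locally uniformly in $x\in(0,\infty)$,*

$$
\int\chi\,d\mu_x\to\sum_{n\ge1}p_n(x)\,\chi(\sqrt n).
$$

*b) $\langle w^2\rangle\to1-e^{-2x}$ locally uniformly in $(0,\infty)$, and $\langle w_{yy}^2\rangle\to\coth x$ in $L^1_{\rm loc}(0,\infty)$.*

*c) For each member of the sequence there are mutually orthogonal functions $\varphi_n$ on $\mathbb T$ such that $\langle\varphi_n^2\rangle\to1$ and $\langle(\ddot\varphi_n+n\varphi_n)^2\rangle\to0$ for every $n$, and such that, for every compact $I\subset(0,\infty)$,*

$$
\lim_{m\to\infty}\ \limsup\ \sup_{x\in I}\Big\langle\Big(w-2\sinh x\sum_{n\le m}e^{-nx}\varphi_n\Big)^2\Big\rangle=0 .
$$

*d) $d(\ell)\to0$ for every sequence of points with $\ell\to0$ and $\ell/\varepsilon\to\infty$.*

**Remark 3.4.**

(i) If $\mu_x$ has at most $m$ atoms, its distribution function takes at most $m+1$ values, so $d(x)\ge1/(2m+2)$. By Theorem 3.2 b), a pattern with at most $m$ active modes at each $x$ costs at least $(2+c_0)\log\frac1\varepsilon-C$, with $c_0=c_0(m,\bar\Lambda)>0$.

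(ii) Our competitors vanish near $x=0$. Both theorems therefore also hold for a pinned or clamped edge.

(iii) The phases and the slow lateral modulation of the $\varphi_n$ are left undetermined.

**The constant $C_*$.** A *core* on $(0,R)$ is a finite or countable collection of numbers $\kappa_i\ge0$ and functions $\alpha_i\in W^{1,2}(0,R)$ with $\alpha_i(0)=0$. Its energy is

$$
\mathcal H_R=\int_0^R\Big[\Big(\sum_i\kappa_i^2\alpha_i^2-\frac t{1+t}\Big)^2+\sum_i\Big(\dot\alpha_i+\Big(\kappa_i^2-\frac1{1+t}\Big)\alpha_i\Big)^2\Big]dt .
$$

Let $H(M,R)$ be the infimum of $\mathcal H_R$ over cores with $\sum\alpha_i^2\le M(1+t)$. We define

$$
H_*=\inf_{M>0}\ \sup_{R>0}H(M,R),\qquad C_*=H_*-1-2\log2 . \tag{3.2}
$$

Then $0\le H_*\le\frac43$. To see this, take $\kappa_n^2=n\theta$ and $\alpha_n=2\sqrt\theta\,t\,e^{-n\theta(1+t)}$ for $n\in\mathbb N$. We have $\sum\alpha_n^2\le2t^2/(1+t)$, so the second part of $\mathcal H_R$ is at most $\int_0^\infty2(1+t)^{-3}dt=1$. As $\theta\to0$, the first part tends to $\int_0^Rt^2(1+t)^{-4}dt\le\frac13$.

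## 4. Compactness and lower bound

Let $\varepsilon\le1$, and set

$$
c(x)=\coth(x+\varepsilon),\qquad m_\varepsilon=\int_0^\infty\big(2(c-1)-\varepsilon(c-1)^2\big)dx .
$$

We have $0<c-1\le1/(x+\varepsilon)$, $\dot c=1-c^2$ and $\int_0^\infty(c-1)\,dx=-\log(1-e^{-2\varepsilon})$. It follows that

$$
m_\varepsilon=2\log\frac1\varepsilon-1-2\log2+o(1)\qquad\text{as }\varepsilon\to0. \tag{4.1}
$$

**Lemma 4.1 (Factorization).** *If $f(0)=0$ and $Q_k(f)<\infty$, then*

$$
Q_k(f)=\int_0^\infty\big(\dot f+(k^2-c)f\big)^2dx+\int_0^\infty2(c-1)k^2f^2\,dx .
$$

*Proof.* Since $\dot c=1-c^2$,

$$
\big(\dot f+(k^2-c)f\big)^2+2(c-1)k^2f^2=\dot f^2+(k^2-1)^2f^2+\frac d{dx}\big((k^2-c)f^2\big).
$$

It remains to check that $(k^2-c)f^2\to0$ at infinity. If $k^2\ne1$, then $f\in W^{1,2}(0,\infty)$. If $k^2=1$, then $f^2=O(x)$, while $c-1$ decays exponentially. ∎

To apply the lemma we remove the boundary values of a family. Put

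$$
b_k=a_k(0)e^{-(1+k^2)x},\qquad f_k=a_k-b_k,\qquad r_k=\dot f_k+(k^2-c)f_k,
$$

$$
Z=\sum k^2b_k^2,\qquad \tilde A=\sum k^2f_k^2,\qquad V=\sum f_k^2,\qquad T=A-1+\varepsilon(c-1).
$$

The *defect* of the family is the measure

$$
\mathcal D=\Big(\frac{T^2}\varepsilon+\sum_kr_k^2\Big)dx
$$

on $(0,\infty)$, with total mass $|\mathcal D|$. Completing the square gives

$$
\frac1\varepsilon(A-1)^2+2(c-1)A=\frac{T^2}\varepsilon+2(c-1)-\varepsilon(c-1)^2. \tag{4.2}
$$

Hence, by Lemma 4.1,

$$
\mathcal G(a)=m_\varepsilon+|\mathcal D|\qquad\text{if }a_k(0)=0\text{ and }Q_k(a_k)<\infty\text{ for all }k. \tag{4.3}
$$

In general, $\sum|k|a_k(0)^2\le\sqrt{\Lambda\varepsilon}\,\mathcal M$. The function $|k|e^{-2k^2x}$ has $L^2$ norm at most $\frac12$ and is bounded by $x^{-1/2}$. The triangle inequality therefore gives

$$
\|e^{2x}Z\|_2\le\sqrt{\Lambda\varepsilon}\,\mathcal M,\qquad Z(x)\le\sqrt{\Lambda\varepsilon/x}\;\mathcal M,\qquad \big|\tilde A^{1/2}-A^{1/2}\big|\le Z^{1/2}. \tag{4.4}
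$$

In the next four statements, all families satisfy $\mathcal G(a)<\infty$, and $\varepsilon,\Lambda\le1$.

**Lemma 4.2 (The meniscus).** *The defect is finite, and*

$$
\mathcal G(a)\ge m_\varepsilon+|\mathcal D|+\mathcal M-C\Lambda^{1/4}\big(1+|\mathcal D|+\mathcal M\big).
$$

*Proof.* We have $f_k(0)=0$ and $-\ddot b_k+(k^2-1)^2b_k=-4k^2b_k$. An integration by parts and Lemma 4.1 yield

$$
Q_k(a_k)\ge Q_k(f_k)-8k^2\!\int f_kb_k\ \ge\int r_k^2+\int2(c-1)k^2a_k^2-\int4(c+1)k^2|a_kb_k| .
$$

We sum over $k$ and use (4.2). The sum of the last terms is at most $\int4(c+1)\sqrt{AZ}$, which we now estimate.

The weight $\omega=4(c+1)e^{-x}$ satisfies $\omega\lesssim1/(x+\varepsilon)$. Thus $\|\omega\|_{4/3}\lesssim\varepsilon^{-1/4}$ and $\|\omega\|_2\lesssim\varepsilon^{-1/2}$. The number $D_0=\|T\|_2^2/\varepsilon$ is finite, and $\|A-1\|_2\le\sqrt\varepsilon\,(1+D_0^{1/2})$. By $\sqrt A\le1+|A-1|^{1/2}$, Hölder's inequality and (4.4),

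$$
\int4(c+1)\sqrt{AZ}\le\big(\|\omega\|_{4/3}+\|\omega\|_2\|A-1\|_2^{1/2}\big)\|e^{2x}Z\|_2^{1/2}\lesssim\Lambda^{1/4}\big(1+D_0^{1/4}\big)\mathcal M^{1/2}.
$$

This is finite, so $|\mathcal D|<\infty$. Young's inequality and $D_0\le|\mathcal D|$ conclude the proof. ∎

The measure $\mu_x$ does not see very low frequencies. The next estimate controls them.

**Lemma 4.3 (Amplitude).** *Let $\Phi(x)=\int_x^\infty\big(\frac{x+\varepsilon}{z+\varepsilon}\big)^{1/2}d\mathcal D(z)$. Then, for all $x\ge0$,*

$$
V(x)\lesssim(x+\varepsilon)\big(1+\Phi(x)\big)+\mathcal M\sqrt{\varepsilon(x+\varepsilon)} .
$$

*Proof.* By Lemma 4.1 and $\tilde A\le2A+2Z$, we have

$$
\sum\|\dot f_k\|_2^2\le|\mathcal D|+\int2(c-1)\tilde A<\infty .
$$

So $V$ is locally absolutely continuous and grows at most linearly. Moreover,

$$
\dot V=2cV-2\tilde A+2\sum f_kr_k\ge\frac32cV-2\tilde A-\frac2c\sum r_k^2 .
$$

We use $A\le2+T^2$ and $\varepsilon\le2/c$, multiply by the integrating factor, and integrate from $x$ to infinity. This gives

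$$
V(x)\lesssim\int_x^\infty\Omega\,(1+Z)\,dz+\int_x^\infty\frac\Omega c\,d\mathcal D,\qquad \Omega(z)=\Big(\frac{\sinh(x+\varepsilon)}{\sinh(z+\varepsilon)}\Big)^{3/2}.
$$

Put $s=x+\varepsilon$. For $z\ge x$ we have $\Omega(z)\le(s/(z+\varepsilon))^{3/2}$ and

$$
\frac{\Omega(z)}{c(z)}=\Omega(z)^{1/3}\frac{\sinh s}{\cosh(z+\varepsilon)}\le s\Big(\frac s{z+\varepsilon}\Big)^{1/2}.
$$

Finally, $\int_x^\infty\Omega Z\le\sqrt s\,\|Z\|_2\le\mathcal M\sqrt{\varepsilon s}$ by (4.4). ∎

From the definition of $\Phi$ and Fubini's theorem, for $0<x\le x'$,

$$
\max\big\{\Phi(x'),\,\mathcal D((x,x'))\big\}\le\Big(\frac{x'}x\Big)^{1/2}\Phi(x),\qquad \int_\varepsilon^\infty\Phi(x)\frac{dx}x\le4|\mathcal D|. \tag{4.5}
$$

We now show that a small defect at a length scale $\ell$ determines the spectrum at that scale. Two cases are treated together:

$$
\text{(I)}\quad \ell=1,\quad \phi(t)=\sinh t,\quad \lambda_*=4\sum_{n\ge1}\delta_n;
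$$

$$
\text{(II)}\quad \ell\to0,\quad \phi(t)=t,\quad \lambda_*=4\,dg\ \text{ on }(0,\infty).
$$

In both cases $\int ge^{-2gt}d\lambda_*(g)=\phi(t)^{-2}$. In case (I) this is (2.3).

**Proposition 4.4 (Compactness).** *Consider a sequence of parameters, families and lengths $\ell$ as in (I) or (II). Suppose that*

$$
(1+\mathcal M)^2\,\varepsilon/\ell\to0,\qquad \Phi(\ell t)\to0\quad\text{for every }t>0. \tag{4.6}
$$

*Set $g_k=\ell k^2$ and $\Theta_k(t)=\ell^{-1/2}f_k(\ell t)/\phi(t)$. Then $(\dot\Theta_k+g_k\Theta_k)_k\to0$ in $L^2_{\rm loc}((0,\infty);\ell^2)$. If $\psi$ is continuous on $[0,\infty)$ and $\psi(g)=O(1+g)$, then*

$$
\sum_k\psi(g_k)\Theta_k(t)^2\to\int\psi(g)e^{-2gt}\,d\lambda_*(g) \tag{4.7}
$$

*locally uniformly in $t>0$. If $\psi(g)=O(1+g^2)$, then (4.7) holds in $L^1_{\rm loc}(0,\infty)$. In case (II), $d(\ell)\to0$.*

*Proof. Step 1: the limiting equation.* By Lemma 4.3, (4.5) and (4.6), locally uniformly in $t>0$,

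$$
\phi(t)^2\sum\Theta_k(t)^2=V(\ell t)/\ell\le Ct+o(1). \tag{4.8}
$$

Also $\mathcal D((\ell t_0,\ell t_1))\to0$ whenever $0<t_0<t_1$. A computation gives

$$
\rho_k:=\dot\Theta_k+g_k\Theta_k=\frac{\ell^{1/2}r_k(\ell t)}{\phi}+\Big(\ell c(\ell t)-\frac{\dot\phi}\phi\Big)\Theta_k .
$$

The bracket tends to zero locally uniformly, which proves the first claim.

The bound on $\mathcal D$ also gives $A(\ell\,\cdot)\to1$ in $L^2_{\rm loc}$. By (4.4), $Z(\ell\,\cdot)\to0$ locally uniformly. Hence

$$
\phi^2\sum g_k\Theta_k^2=\tilde A(\ell\,\cdot)\to1\qquad\text{in }L^1_{\rm loc}(0,\infty). \tag{4.9}
$$

*Step 2: propagation from one section.* Fix $t_0>0$ and let $z_k(t)=\Theta_k(t)-e^{-g_k(t-t_0)}\Theta_k(t_0)$. Then $z_k(t_0)=0$ and $\dot z_k+g_kz_k=\rho_k$. Squaring and integrating, we get

$$
g_kz_k(t)^2+\int_{t_0}^t\big(\dot z_k^2+g_k^2z_k^2\big)=\int_{t_0}^t\rho_k^2 .
$$

Consequently, for every $t_1>t_0$,

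$$
\sup_{[t_0,t_1]}\sum(1+g_k)z_k^2+\int_{t_0}^{t_1}\sum g_k^2z_k^2\to0. \tag{4.10}
$$

By (4.8), a subsequence of the measures $\sum\Theta_k(t_0)^2\delta_{g_k}$ converges weakly-\* to a finite measure $\lambda$ on $[0,\infty)$. As $t$ ranges over a compact subset of $(t_0,\infty)$, the functions $\psi(g)e^{-2g(t-t_0)}$ form a compact subset of $C_0([0,\infty))$. Together with (4.10) and the Cauchy–Schwarz inequality, this gives

$$
\sum\psi(g_k)\Theta_k(t)^2\to\int\psi(g)e^{-2g(t-t_0)}d\lambda(g)\qquad\text{on }(t_0,\infty), \tag{4.11}
$$

in the two senses stated in the proposition.

*Step 3: identification of the limit.* Take $\psi(g)=g$ in (4.11). By (4.9),

$$
\int ge^{-2g(t-t_0)}d\lambda=\phi(t)^{-2}=\int ge^{-2gt}d\lambda_*\qquad\text{for all }t>t_0 .
$$

A positive measure is determined by its Laplace transform on a half-line. Therefore $\lambda=e^{-2gt_0}\lambda_*$ on $(0,\infty)$.

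Next take $\psi=1$. By (4.8), $\lambda(\{0\})\phi(t)^2\le Ct$ for all $t>t_0$, which forces $\lambda(\{0\})=0$. The limit is thus independent of the subsequence. Since $t_0$ was arbitrary, (4.7) follows.

In case (II), take $t=1$ and $\psi(g)=g\chi(g)$ with $\chi$ bounded and continuous. As $Z(\ell)\to0$, we obtain

$$
\int\chi(\ell k^2)\,d\mu_\ell\to\int_0^\infty\chi(g)\,4ge^{-2g}dg .
$$

The limit has no atoms, so the distribution functions converge uniformly. ∎

**Proposition 4.5 (Lower bound).** *If $\varepsilon,\Lambda\to0$, then $\liminf(\mathcal G(a)-m_\varepsilon)\ge H_*$. If in addition $\mathcal G(a)-m_\varepsilon\to H_*$, then $\mathcal M\to0$, and $\mathcal D((\ell,\infty))\to0$ whenever $\ell/\varepsilon\to\infty$.*

*Proof.* We may assume that $\mathcal G(a)-m_\varepsilon$ is bounded above. By Lemma 4.2, $|\mathcal D|+\mathcal M$ is bounded and

$$
\mathcal G(a)-m_\varepsilon\ge|\mathcal D|+\mathcal M-o(1).
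$$

By Lemma 4.3 there is a fixed $M$ with $V(x)\le M(x+\varepsilon)$ for all $x$.

Fix $R$, and consider the core $\kappa_k=\sqrt\varepsilon\,|k|$, $\alpha_k(t)=\varepsilon^{-1/2}f_k(\varepsilon t)$. It satisfies $\sum\alpha_k^2\le M(1+t)$ and $\sum\kappa_k^2\alpha_k^2=\tilde A(\varepsilon t)$. A change of variables gives

$$
\mathcal D((0,R\varepsilon))=\int_0^R\Big[\big(A(\varepsilon t)-1-\varepsilon+\varepsilon c(\varepsilon t)\big)^2+\sum\big(\dot\alpha_k+(\kappa_k^2-\varepsilon c(\varepsilon t))\alpha_k\big)^2\Big]dt. \tag{4.12}
$$

Here $\varepsilon c(\varepsilon t)\to1/(1+t)$ uniformly on $[0,R]$, and $A(\varepsilon\,\cdot)$ is bounded in $L^2(0,R)$. By (4.4), $\|Z(\varepsilon\,\cdot)\|_2\le\sqrt\Lambda\,\mathcal M\to0$. Since $|A-\tilde A|\le2\sqrt{AZ}+Z$, it follows that $(A-\tilde A)(\varepsilon\,\cdot)\to0$ in $L^2(0,R)$.

Hence $\mathcal D((0,R\varepsilon))\ge H(M,R)-o(1)$, and so

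$$
\mathcal G(a)-m_\varepsilon\ge H(M,R)+\mathcal D((R\varepsilon,\infty))+\mathcal M-o(1).
$$

Both claims follow, because $\sup_RH(M,R)\ge H_*$. ∎

*Proof of Theorem 3.2 b).* Replacing $(\varepsilon,\Lambda)$ by $(L_0\varepsilon,\Lambda/L_0)$ with $L_0\ge1$ leaves $\mathcal M$ unchanged and does not increase $\mathcal G$. For fixed $L_0$ it changes the claimed bound only by a constant, and the claim is trivial if $L_0\varepsilon>1$. We may therefore assume that $\mathcal G(a)<\infty$, and that $\Lambda\le1$ is so small that Lemma 4.2 and (4.1) give

$$
\mathcal G(a)\ge2\log\frac1\varepsilon+\frac12\big(|\mathcal D|+\mathcal M\big)-C. \tag{4.13}
$$

There is $L=L(\tau)\ge1$ such that $d(x)\le\tau$ whenever

$$
L(1+\mathcal M)^2\varepsilon\le x\le1/L\qquad\text{and}\qquad\Phi(x/L)\le1/L .
$$

Otherwise we could choose counterexamples with $L\to\infty$ and put $\ell=x$. By (4.5), $\Phi(\ell t)\le(t/L)^{1/2}$ for $t\ge1/L$. Then (4.6) would hold, contradicting case (II) of Proposition 4.4.

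By Chebyshev's inequality and (4.5), the remaining points of $(\varepsilon,1)$ have $dx/x$-measure at most

$$
2\log L+2\mathcal M+4L|\mathcal D| .
$$

Inserting this in (4.13) proves the claim. ∎

## 5. Upper bound

**Proposition 5.1 (Upper bound).** *For every $\beta\in(0,1)$ there are $\varepsilon_\beta,C_\beta>0$ with the following property. For all $\varepsilon\le\varepsilon_\beta$, $\Lambda>0$ and $N\in\mathbb N$, there is an admissible triple, vanishing near $x=0$, with*

$$
\mathcal F(u,v,w)\le m_\varepsilon+H_*+\beta+CN^{-2}+C_\beta(\Lambda+\Lambda^2).
$$

**Plan of the construction.** The frequencies $\sqrt n$ need not be admissible. They are also so close to each other that their beats could generate a large strain. We move the masses $p_n$ to a graded grid, fine enough to keep the defect small and sparse enough to keep the beats under control. We then attach a nearly optimal core and solve for the in-plane displacement.

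**Discretisation of the cascade.** Fix $\eta\in(0,\frac12]$. Let $J=\lceil\eta^{-1}\varepsilon^{-1/10}\rceil$ and

$$
\hat k_j=(J/j)^5,\qquad k_j=\lfloor N\hat k_j\rfloor/N,\qquad 1\le j\le J .
$$

If $i<j$ and $k_i\ne k_j$, then $\hat k_i-\hat k_j\le k_i-k_j+1/N\le2(k_i-k_j)$. Also $\hat k_i-\hat k_j\ge\hat k_i/j$. Hence

$$
k_i-k_j\ge\frac{k_i}{2j}. \tag{5.1}
$$

For $1\le n\le n_1:=\lceil1/\varepsilon\rceil$, put $k(n)=k_{j(n)}$ with $j(n)=\lceil Jn^{-1/10}\rceil$. For each value $k$ taken by $k(n)$, define

$$
I_k=\{n\le n_1:k(n)=k\},\qquad h_k(x)=\frac1k\Big(\sum_{n\in I_k}p_n(s)\Big)^{1/2},\qquad s=x+\varepsilon .
$$

**Lemma 5.2 (Discretisation).** *With constants independent of $\varepsilon\le1$, $\eta$ and $N$:*

*(i) $0\le\sum k^2h_k^2-1+\varepsilon(c-1)\le\varepsilon/s$, and $\sum h_k^2\lesssim s$;*

*(ii) $\sum\|\dot h_k+(k^2-c)h_k\|_2^2\lesssim\eta^2+N^{-2}$;*

*(iii) $h_k\lesssim\min\{ks,1/k\}$, $\ |\dot h_k|\lesssim ke^{-k^2s/4}$, and $|\ddot h_k|\lesssim k^3e^{-k^2s/4}$.*

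*Proof.* The number $z=Jn^{-1/10}$ satisfies $z\ge\eta^{-1}(n\varepsilon)^{-1/10}\ge1$, and $\hat k_{j(n)}=\sqrt n\,(z/\lceil z\rceil)^5$. It follows that $k(1)=1$, $k(n)\ge1$, and

$$
\frac{\sqrt n}{64}\le k(n)\le\sqrt n,\qquad 1-\frac{k(n)}{\sqrt n}\le5\eta(n\varepsilon)^{1/10}+\frac1{N\sqrt n}. \tag{5.2}
$$

(i) By (2.4), the omitted mass satisfies

$$
\sum_{n>n_1}p_n(s)\le\frac1{n_1}\sum_n(n-1)p_n(s)\le\varepsilon(c-1).
$$

This gives the first claim. The second follows from $\sum h_k^2\lesssim\sum p_n(s)/n\le2s$.

(ii) By (2.5),

$$
\dot h_k+(k^2-c)h_k=\frac1{k^2h_k}\sum_{n\in I_k}(k^2-n)p_n(s).
$$

The term $n=1$ vanishes. By the Cauchy–Schwarz inequality, (2.5) and (5.2), the sum in (ii) is at most

$$
\sum_{n=2}^{n_1}\frac{(k(n)^2-n)^2}{k(n)^2\,(n^2-1)}\lesssim\sum_{n=2}^{n_1}\Big(\frac{\eta^2(n\varepsilon)^{1/5}}n+\frac1{N^2n^2}\Big)\lesssim\eta^2+N^{-2}.
$$

(iii) Let $\Sigma_\nu=\sum_{n\in I_k}n(n-1)^\nu e^{-2(n-1)s}$ and $G=\Sigma_0^{1/2}$, so that $h_k=(1-e^{-2s})G/k$. Then

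$$
\dot G=-\Sigma_1/G,\qquad \ddot G=2\Sigma_2/G-\Sigma_1^2/G^3 .
$$

The Cauchy–Schwarz inequality gives $|\dot G|\le\Sigma_2^{1/2}$ and $|\ddot G|\le2\Sigma_4^{1/2}$.

By (5.2), $I_k\subset[k^2,64^2k^2]$, and $n-1\ge k^2/2$ for $n\in I_k\setminus\{1\}$. Thus

$$
|G^{(\nu)}|\lesssim k^{2\nu+2}e^{-k^2s/2}\qquad(\nu=0,1,2),
$$

except when $\nu=0$ and $k=1$, in which case $G\lesssim1$. The product rule now gives (iii). ∎

**Construction of the in-plane displacement.** As in [3, 13], we choose $v$ to remove the oscillation of the lateral strain, and $u$ to remove the shear.

**Lemma 5.3 (In-plane displacement).** *Let $\varepsilon\le1$. Let $k_j\in\mathbb N/N$ be finitely many frequencies, labelled by distinct positive integers, such that*

$$
k_j\le C_0\varepsilon^{-1/2}j^{-5},\qquad |k_i-k_j|\ge\frac{\max\{k_i,k_j\}}{C_0\max\{i,j\}}\quad(i\ne j). \tag{5.3}
$$

*Let $a_j$ be smooth functions, vanishing near $0$, such that*

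$$
k_j\|a_j\|_\infty+\frac{\|\dot a_j\|_\infty}{k_j}+\|\dot a_j\|_2+\frac{\|\ddot a_j\|_{L^2(C_0\varepsilon,\infty)}}{k_j^2}+\frac{\sqrt\varepsilon\,\|\ddot a_j\|_2}{k_j}\le C_0. \tag{5.4}
$$

*Then for $w=\sum a_je_{k_j}$ there are $u,v$, vanishing near $x=0$, with*

$$
\mathcal F(u,v,w)\le\mathcal G(a)+C(C_0)(\Lambda+\Lambda^2).
$$

*Proof.* Constants in this proof may depend on $C_0$. Since $w$ is a sum of sines, $\langle w_xw_y\rangle=0$. We may therefore define periodic functions

$$
v=-\partial_y^{-1}(w_y^2-A),\qquad u=-\partial_y^{-1}(v_x+2w_xw_y)-\int_0^x\langle w_x^2\rangle\,dx' .
$$

Then $v_y+w_y^2=A$, so $\mathcal F=\mathcal G(a)+\mathcal R$. The first term of $\mathcal R$ vanishes. By (5.3) and (5.4), its last two terms are at most

$$
C(\Lambda+\Lambda^2)\,\varepsilon\sum k_j^2\lesssim\Lambda+\Lambda^2 .
$$

It remains to estimate $S=u_x+w_x^2$. We have $\langle S\rangle=0$ and

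$$
S_{yy}=(w_y^2)_{xx}-2(w_xw_y)_{xy}+(w_x^2)_{yy}-\ddot A=2(w_{xy}^2-w_{xx}w_{yy})-\ddot A .
$$

The pair $(i,j)$ contributes the frequencies $k_i\pm k_j$. Those which are not zero have modulus at least $d_{ij}$, where $d_{ij}=|k_i-k_j|$ for $i\ne j$ and $d_{jj}=k_j$. By the triangle inequality,

$$
\Big(\int_0^\infty\langle S^2\rangle\,dx\Big)^{1/2}\lesssim\sum_{i,j}\frac{k_ik_j\|\dot a_i\dot a_j\|_2+k_j^2\|\ddot a_ia_j\|_2}{d_{ij}^2}.
$$

By (5.4), $\|\dot a_i\dot a_j\|_2\lesssim k_j$. On $(0,C_0\varepsilon)$ we have $|a_j|\lesssim k_j\varepsilon$. Splitting the integral at $C_0\varepsilon$ gives

$$
\|\ddot a_ia_j\|_2\lesssim\sqrt\varepsilon\,k_ik_j+k_i^2/k_j .
$$

Since $\sqrt\varepsilon\,k_j\lesssim1$, each numerator is at most $Ck_ik_j\max\{k_i,k_j\}$. By (5.3), the double sum is therefore bounded by a constant times

$$
\sum_{i,j}\min\{k_i,k_j\}\max\{i,j\}^2\lesssim\varepsilon^{-1/2}\sum_{i,j\ge1}\max\{i,j\}^{-3}\lesssim\varepsilon^{-1/2}.
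$$

Hence $\Lambda^2\varepsilon\int\langle S^2\rangle\,dx\lesssim\Lambda^2$. ∎

*Proof of Proposition 5.1. Step 1: the core.* Choose $M$ with $\sup_RH(M,R)\le H_*+\beta/4$, and let $R\ge16$. There is a core $(\kappa_i,\alpha_i)_{i\le m}$, with distinct $\kappa_i>0$ and smooth $\alpha_i$ vanishing near $0$, such that

$$
\mathcal H_R\le H_*+\beta/2,\qquad \sum\alpha_i^2\le(M+1)(1+t).
$$

Indeed, start from a nearly optimal core and delete the terms with $\kappa_i=0$, which does not increase $\mathcal H_R$. Truncate to finitely many terms, using dominated convergence. For a finite core, $\mathcal H_R$ is continuous in $\kappa_i$ and in $\alpha_i\in W^{1,2}(0,R)$, so a small perturbation gives the remaining properties.

Choose $\eta$ such that no $\kappa_i$ belongs to $\{(\eta j)^{-5}:j\in\mathbb N\}$. This excludes only countably many values. Put $k_i'=\lfloor N\kappa_i/\sqrt\varepsilon\rfloor/N$. As $\varepsilon\to0$,

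$$
\sqrt\varepsilon\,k_i'\to\kappa_i,\qquad \sup_{j\le J}\big|\sqrt\varepsilon\,k_j-(\eta j)^{-5}\big|\to0,
$$

uniformly in $N$. For small $\varepsilon$, the $k_i'$ are thus separated from each other and from the grid by a fixed multiple of $\varepsilon^{-1/2}$.

*Step 2: joining the core to the cascade.* Take a smooth $\vartheta:[0,\infty)\to[0,\frac\pi2]$ with $\vartheta=0$ on $[0,\sqrt R]$, $\vartheta=\frac\pi2$ on $[R/2,\infty)$, and $|\dot\vartheta(t)|\lesssim1/(t\log R)$. With $t=x/\varepsilon$, define

$$
a_{k_i'}(x)=\sqrt\varepsilon\,\alpha_i(t)\cos\vartheta(t),\qquad a_k(x)=h_k(x)\sin\vartheta(t).
$$

The spectral measure of this family is a convex combination of those of the core and of the cascade, with weights $\cos^2\vartheta$ and $\sin^2\vartheta$. The same is then true of $T$.

The terms of $(r_k)_k$ which contain $\dot\vartheta$ have squared $L^2$ norm at most

$$
C(M+1)\int\dot\vartheta^2(1+t)\,dt\lesssim\frac{M+1}{\log R}.
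$$

We use the convexity of the square for $T$, the change of variables (4.12) for the core, and Lemma 5.2 (i), (ii) for the cascade. This yields

$$
|\mathcal D|^{1/2}\le\Big(\mathcal H_R+o(1)+R^{-1/2}+C\eta^2+CN^{-2}\Big)^{1/2}+C\Big(\frac{M+1}{\log R}\Big)^{1/2},
$$

where $o(1)\to0$ as $\varepsilon\to0$, uniformly in $N$. We fix $R$ large, then the core, then $\eta$ small, and finally $\varepsilon_\beta$ small. By (4.3),

$$
\mathcal G(a)\le m_\varepsilon+H_*+\beta+CN^{-2}.
$$

*Step 3: the remaining energy.* Give $k_i'$ the label $i$. Give each grid frequency in use the label $m+j$, where $j$ is one of the indices with $k_j=k$. Then (5.3) follows from (5.1) and Step 1.

Condition (5.4) holds for the core modes by scaling. For the other modes it follows from Lemma 5.2 (iii), because on $(0,R\varepsilon)$ we have $|\dot a_k|\le C_\beta k$ and $|\ddot a_k|\le C_\beta k/\varepsilon$. The resulting constant $C_0\ge R$ does not depend on $\varepsilon$, $\Lambda$ or $N$. Lemma 5.3 completes the proof. ∎

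*Proof of Theorem 3.2 a) and c).* The lower bound in a) follows from b) and (3.1). The upper bound follows from Proposition 5.1 with $\beta=\frac12$ when $\varepsilon\le\varepsilon_{1/2}$. For larger $\varepsilon$, apply Lemma 5.3 to the single frequency $1$, with a fixed smooth amplitude that vanishes near $0$ and equals $1$ for $x\ge1$.

Part c) follows from (3.1), Propositions 4.5 and 5.1, (4.1) and (3.2). ∎

## 6. Structure of minimizers

*Proof of Theorem 3.3.* By (3.1) and Propositions 4.5 and 5.1, we have $\mathcal G(a)-m_\varepsilon\to H_*$. Hence $\mathcal M\to0$. Since $\Phi(x)\le\mathcal D((x,\infty))$, condition (4.6) holds whenever $\ell/\varepsilon\to\infty$. Case (II) of Proposition 4.4 gives d).

Now take $\ell=1$. As $\sum a_k(0)^2\le\mathcal M\to0$, we have $\sum(1+k^4)b_k^2\to0$ locally uniformly in $(0,\infty)$. We may thus replace $f_k$ by $a_k$ in (4.7), which becomes

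$$
\sum_k\psi(k^2)a_k(x)^2\to4\sinh^2x\sum_{n\ge1}\psi(n)e^{-2nx}. \tag{6.1}
$$

The choices $\psi(g)=g\chi(\sqrt g)$, $\psi=1$ and $\psi(g)=g^2$ give a) and b).

For c), let $\Pi_n$ be the projection onto the frequencies with $|k^2-n|<\frac12$, and set

$$
\varphi_n=\frac{e^n}2\sum_{|k^2-n|<1/2}\Theta_k(1)\,e_k .
$$

These functions are mutually orthogonal. The measure $\lambda_*$ does not charge half-integers, so (4.7) and (6.1) also hold for indicators of intervals with half-integer endpoints. This gives $\langle\varphi_n^2\rangle\to1$.

The choice $\psi(g)=\operatorname{dist}(g,\mathbb N)^2$ in (4.7) gives

$$
\sum_{|k^2-n|<1/2}(k^2-n)^2\Theta_k^2\to0\qquad\text{locally uniformly}.
$$

In particular, $\langle(\ddot\varphi_n+n\varphi_n)^2\rangle\to0$. It also follows that, on the same set of frequencies,

$$
\frac d{dx}\big(e^{nx}\Theta_k\big)=e^{nx}\big(\rho_k-(k^2-n)\Theta_k\big)\to0\qquad\text{in }L^2_{\rm loc}((0,\infty);\ell^2).
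$$

Integrating from $x=1$, we find that $\langle(\Pi_nw-2\sinh(x)e^{-nx}\varphi_n)^2\rangle\to0$ locally uniformly. Finally, by (6.1), the mean square of $w-\sum_{n\le m}\Pi_nw$ converges locally uniformly to

$$
4\sinh^2x\sum_{n>m}e^{-2nx}\le e^{-2mx}.
$$

This proves c). ∎

We close with the model used in [7] for a small ratio of compression to tension. In our variables it consists in minimizing

$$
\mathcal Q(a)=\sum_kQ_k(a_k)\qquad\text{subject to}\qquad A\equiv1,\quad a_{k_e}(0)=1/k_e,\quad a_k(0)=0\ \ (k\ne k_e).
$$

The frequencies are arbitrary real numbers, and $k_e>1$ is the wavenumber imposed at the edge. A period-fissioning pattern has at most two active modes at each $x$, whatever the number of its strips.

**Corollary 6.1 (Period fissioning is not optimal).** *We have $\inf\mathcal Q=4\log k_e+O(1)$. For every $m$ there are $c_m,C_m>0$ such that each competitor with at most $m$ active modes at every $x$ satisfies*

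$$
\mathcal Q(a)\ge(4+c_m)\log k_e-C_m .
$$

*Proof.* Put $\varepsilon=k_e^{-2}$ and $\Lambda=1$. Every competitor has $\mathcal G=\mathcal Q+\mathcal M$ with $\mathcal M\le\sqrt2$. Both lower bounds follow from Theorem 3.2 b) and Remark 3.4 (i).

For the upper bound, let $\vartheta(x)=\frac\pi2\min\{x/\varepsilon,1\}$ and

$$
a_{k_e}=\frac{\cos\vartheta}{k_e},\qquad a_{-\sqrt n}=\Big(\frac{p_n(x+\varepsilon)}n\Big)^{1/2}\sin\vartheta\quad(n\ge1).
$$

Then $A\equiv1$ and $Q_{k_e}(a_{k_e})\lesssim1$. By Lemma 4.1, (2.4) and (2.5), the other modes cost at most

$$
\int_0^\varepsilon2(x+\varepsilon)\,\dot\vartheta^2\,dx+\int_0^\infty2(c-1)\,dx\le4\log k_e+C .\qquad∎
$$
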